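\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\def\M{\mathfrak M}\def\Q{\mathfrak Q}\def\E{\mathfrak E}\def\PP{\mathfrak P}
\def\O{\mathcal O}\def\G{\mathcal G}\def\L{\mathcal L}
\def\RG{\mathbf R\Gamma}\def\RH{\mathbf R\mathrm{Hom}}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Nm}{Nm}

\begin{document}
\title{On the strange duality conjecture for arbitrary surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Le Potier's strange duality for moduli spaces of sheaves with fixed determinant over every smooth complex projective surface, in all ranks at least $2$, when the two discriminants are large. There is no hypothesis on the irregularity, the geometric genus or the Kodaira dimension. For unequal ranks, we also obtain a vanishing theorem for the theta bundle. The main tool is an interpolation formula for generalized theta functions.
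\end{abstract}
\maketitle

\section{Introduction}

Marian and Oprea \cite{MO2} formulated a version of Le Potier's strange duality conjecture \cite{LP} for abelian surfaces in which both determinants are fixed. In \cite{MO4} they proved it for products of a curve with an elliptic curve, for sheaves of equal ranks and fiber degree $1$. We show that for large discriminants this version holds on every surface.

\subsection{The strange duality morphism}
Let $(X,H)$ be a polarized smooth complex projective surface, with canonical class $K_X$, irregularity $q$ and geometric genus $p_g$. For a class $x$ of positive rank, put
$$\nu(x)=\frac{c_1(x)}{\rk x},\qquad \Delta(x)=\frac{\nu(x)^2}{2}-\frac{\mathrm{ch}_2(x)}{\rk x}.$$
Consider classes $v,w$ of ranks $r,s$, with fixed determinants, such that $\chi(v\cdot w)=0$ and
$$\nu(v)+\nu(w)=th,\qquad h\text{ ample},\quad h^2=1,\quad t>0.$$
Orthogonality means that
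\begin{equation}\label{orth}\Delta(v)+\Delta(w)=\tfrac12t^2-\tfrac12t\,K_X\cdot h+\chi(\O_X).\end{equation}
Let $\M_v^+$ and $\M_w^+$ be the stacks of Gieseker $H$-semistable sheaves with these classes and determinants. For $t$ large, the complex $\RG(E\otimes F)$ over $\M_v^+\times\M_w^+$ has amplitude $[0,1]$ and rank $0$. Its determinant is a section $\theta$ of a split line bundle $\Theta_w\boxtimes\Theta_v$, vanishing where $h^1(E\otimes F)\neq0$. It induces
$$\mathsf D^+:H^0(\M_v^+,\Theta_w)^\vee\to H^0(\M_w^+,\Theta_v).$$
Whenever the theta bundles descend, the stacks may be replaced by the moduli spaces.

\subsection{Results}
Let $\Sigma\subset \mathrm{NS}(X)_{\mathbb R}$ be a cone spanned by finitely many very ample classes $H_i$. Every compact set of ample classes lies in such a cone.

\begin{theorem}\label{t1}
Let $r,s\geq2$. There is a constant $C=C(X,\Sigma,r,s)$ with the following property. If $H,h\in\Sigma$ and
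$$\Delta(v)\geq Ct,\qquad\Delta(w)\geq Ct,$$
then $\theta\neq0$ and $\mathsf D^+$ is an isomorphism.
\end{theorem}

By \eqref{orth} the two discriminants add up to about $t^2/2$. For given determinants, the theorem therefore covers all but a fraction $O(1/t)$ of the orthogonal pairs with nonnegative discriminants.

\begin{theorem}\label{t2}
Assume in addition that $r>s$ and that $H$ is proportional to $h$. Then $H^i(\M_v^+,\Theta_w)=0$ for all $i>0$. Hence
$$h^0(\M_w^+,\Theta_v)=h^0(\M_v^+,\Theta_w)=\chi(\M_v^+,\Theta_w).$$
\end{theorem}

\subsection{Comparison}
On curves, strange duality is due to Belkale \cite{Be} and to Marian and Oprea \cite{MO1}. On surfaces, the case $r=s=1$ is classical. The higher rank results that we know of concern special surfaces:
\begin{itemize}
\item rational surfaces \cite{A,BGJ,Da,GL,Y};
\item elliptic or generic $K3$ surfaces, and certain other elliptic surfaces \cite{Ma,MO3};
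\item product or generic abelian surfaces, and products of a curve with an elliptic curve \cite{BMOY,MO4}.
\end{itemize}
The last two groups of results use Fourier--Mukai transforms to pass to Hilbert schemes. For regular surfaces with $p_g>0$, G\"ottsche and Kool \cite{GK} conjecture a formula for the Euler characteristics of theta bundles. Theorem \ref{t2} shows that these numbers count sections.

Theorem \ref{t1} does not settle the conjecture for small discriminants. It also does not contain the results on elliptic fibrations just cited, where the fiber degree is fixed and $h$ approaches the boundary of the ample cone.

\subsection{Method}
We reconstruct a section of a theta bundle from its values on a space of maps to an auxiliary bundle of class $v^\vee+w$. The coefficients in the formula are theta functions. Such an auxiliary bundle is used for enumerative purposes in \cite{MO1,BGJ}. The formula itself is the residue theorem for a kernel with a pole along the diagonal, which is viewed as a degeneracy locus as in \cite{ES}.

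The Picard scheme obstructs this argument in two ways. We treat $H^1(\O_X)$ by moving the auxiliary bundle over the Albanese variety, and $H^2(\O_X)$ by twisting it along the derived directions of the Picard scheme. Unstable objects are handled by the quantization theorem of Teleman and Halpern-Leistner \cite{Te,H1,H2} and by wall-crossing for pairs, in the manner of Thaddeus \cite{Th}.

\section{Moduli spaces of sheaves of large discriminant}

\subsection{Setting}
We assume $r\geq s$ and write
$$R=r+s,\quad k=r-s,\quad \alpha=\Delta(v),\quad a=v^\vee,\quad g=a+w,\quad\gamma=st/R,\quad A=H_1.$$
Duals are derived. Implied constants, and positive constants denoted $c$, depend only on $X,\Sigma,r,s$ and on constants already chosen. The constant $C$ is chosen last. By \eqref{orth}, $t$ is large when $C$ is.

For a class $x$ write
$$\mathrm{ch}(x)\,e^{\nu(v)}=(\rho,\ \mathbf c,\ \epsilon+\rho\alpha),\qquad d=\mathbf c\cdot h,\qquad \mathbf c^\perp=\mathbf c-dh.$$
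We use the slope $\mu(x)=d/\rho$, so that $a,g,w$ have slopes $0,\gamma,t$. For sheaves compared with $v$ we use $\mu'(x)=-\mu(x^\vee)$, so that $\mu'(v)=0$. A coherent sheaf \emph{has slopes $\geq m$} if all its torsion-free quotients do. Upper bounds on slopes refer to subsheaves.

We have $\epsilon(a)=-2r\alpha$ and $\epsilon(w)=O(t)$. For bounded ranks, Riemann--Roch reads
\begin{equation}\label{rr}\chi(x,y)=\rho_x\epsilon_y+\rho_y\epsilon_x+2\alpha\rho_x\rho_y-\mathbf c_x\cdot \mathbf c_y+O(1+|\mathbf c_x|+|\mathbf c_y|).\end{equation}
Set $\psi(y)=\chi(g-y,y)$. If $d=O(t)$, the Hodge index theorem gives
\begin{equation}\label{psi}\psi(y)\leq(R-2\rho)\epsilon+2\alpha\rho(s-\rho)-d(st-d)+O(t).\end{equation}
If $y$ is $\mu$-semistable of slope $m=O(t)$ and rank $\rho\leq R/2$, the Bogomolov inequality $\epsilon\leq\rho(m^2/2-\alpha)$ yields
\begin{equation}\label{f}\psi(y)\leq-\rho f(m)+O(t),\qquad f(m)=k\alpha+stm-Rm^2/2.\end{equation}

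Let $m_-\leq0$ and $m_+\geq2\gamma$ be the roots of $f$. For $k>0$, let $n_+$ be the positive root of $kn^2/2-stn-R\alpha$. Then $Rm_-+kn_+=2st$. Fix a constant $\eta$, large compared with the constants in \eqref{psi} and \eqref{f}, and put
$$m_*=m_-+\eta,\qquad n_*=n_+-\eta\ \ (k>0),\qquad n_*=2st\ \ (k=0).$$
We perturb $n_*$ slightly so that it is not the slope of a sheaf. Note that $m_*+n_*\geq ct$.

\subsection{Local cohomology}
Stacks of sheaves, complexes and pairs carry their natural derived structures \cite{TV}. Fixing the determinant means taking a derived fiber over the derived Picard scheme. The identity component of the latter is $P\times\Lambda$, where
$$P=\mathrm{Pic}^0(X),\qquad\Lambda=\mathrm{Spec}\,\mathrm{Sym}\big(H^2(\O_X)^\vee[1]\big).$$
Let $\xi$ be the tautological line bundle on $X\times\Lambda$. It has unique rational powers and is trivial along every curve in $X$. The sheaf $\O_\Lambda$ has a finite filtration with graded pieces $\wedge^jH^2(\O_X)^\vee[j]$, for $0\leq j\leq p_g$.

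\begin{lemma}\label{loc}
Let $\mathfrak Y$ be quasi-smooth, $\mathfrak S\subset\mathfrak Y$ closed, and $\L$ a line bundle.
\begin{itemize}
\item[(i)] $\RG_{\mathfrak S}(\mathfrak Y,\L)$ lies in degrees $\geq\operatorname{vdim}\mathfrak Y-\dim\mathfrak S$.
\item[(ii)] Suppose $\mathfrak S$ is a derived $\Theta$-stratum, with the convention that its normal complex has positive weights. If the product of $\L$ with the determinant of the normal complex has positive weight, then $\RG_{\mathfrak S}(\mathfrak Y,\L)=0$.
\end{itemize}
\end{lemma}
\begin{proof}
Locally $\O_{\mathfrak Y}$ is a Koszul complex on a smooth scheme, which gives (i). Part (ii) is the quantization theorem \cite[Section 2]{H1}, \cite{H2}. It applies because $\mathfrak S$ and $\mathfrak Y$ are both quasi-smooth, so that $i^!\L$ has the weight of the product in question. The statement is local on the stack of graded objects, so quasi-compactness is not needed.
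\end{proof}

Suppose that $\mathfrak S$ parametrizes objects of class $w$ filtered with factors $x_1,\dots,x_n$, where $x_1$ is a quotient and $x_n$ a subobject. We call $y_j=x_1+\dots+x_j$, for $j<n$, the \emph{vertices}. For two factors of weights $1,0$, the normal complex is $\RH(x_2,x_1)[1]$ and $\Theta_v$ has weight $-\chi(a,x_1)$. The total weight is $-\psi(y_1)$. In general it is $-\sum l_j\psi(y_j)$, where the gaps $l_j>0$ between the weights can be chosen freely. Thus \emph{the local cohomology of $\Theta_v$ vanishes as soon as one vertex has $\psi<0$.}

When the filtered objects have no negative self-extensions, a tangent space estimate gives
\begin{equation}\label{dim}\operatorname{vdim}\mathfrak Y-\dim\mathfrak S\geq-\sum_{i<j}\chi(x_j,x_i)-\sum_{i\leq j}\hom(x_j,x_i\otimes K_X)-O(1).\end{equation}
If $x,x'$ are $\mu$-semistable of bounded ranks and $\mu(x')\geq\mu(x)$, then $\hom(x',x\otimes K_X)=O(1)$, uniformly for polarizations in $\Sigma$. Indeed, the sections of $\mathcal Hom(x',x\otimes K_X)$ generate a subsheaf of bounded degree, which is filtered by rank $1$ sheaves with effective determinants.

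\subsection{General sheaves}
Let $x$ be a class of bounded rank $\geq2$ and large discriminant, with fixed determinant. Let $\M_x^\circ$ be the stack of sheaves that are slope stable for all polarizations in $\Sigma$.

\begin{lemma}\label{gen}
For any polarization in $\Sigma$, the stack of slope semistable sheaves of class $x$ is classical, irreducible, normal and l.c.i. The complement of $\M_x^\circ$ in it has codimension $\geq\Delta(x)-O(1)$. The general sheaf is locally free, and its subsheaves of smaller rank have slope $\leq\mu(x)-c\sqrt{\Delta(x)}$.
\end{lemma}
\begin{proof}
A sheaf in the complement is strictly semistable for some polarization in $\Sigma$. It has two semistable factors with $\zeta=\nu(x_1)-\nu(x_2)$ orthogonal to that polarization. Since $\Delta(x)\leq\Delta(x_1)+\Delta(x_2)-\zeta^2/8$, Riemann--Roch gives $\chi(x_2,x_1)\leq-\Delta(x)+O(1)$. Now apply \eqref{dim}. The remaining assertions hold on the stable locus of each $H_i$ by O'Grady's theorems \cite{OG}, \cite[Chapter 9]{HL}. They extend by the codimension estimate, and by convexity in the polarization.
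\end{proof}

In particular, $\mathsf D^+$ may be computed on $\M_v^\circ\times\M_w^\circ$.

\begin{lemma}\label{glob}
Fix $\varepsilon>0$ and finitely many bundles $\mathcal W$. Let $L$ be a line bundle with $\nu(x)-c_1(L)=t'h+o(t)$, where $ct\leq t'=O(t)$. Assume that $\chi(L,x)/t$ is large. For general $F\in\M_x^\circ$:
\begin{itemize}
\item[(i)] $F\otimes L^{-1}\otimes\mathcal W$ is globally generated and has no higher cohomology;
\item[(ii)] there is a surjection $L^{\oplus n}\to F$, with $n$ bounded, whose kernel has slopes $\geq\mu(L)-\varepsilon t$.
\end{itemize}
\end{lemma}
\begin{proof}
For (i) it suffices that $F\otimes L^{-1}$ be $(-m)$-regular for a large constant $m$. Take a stable bundle $\mathcal V$ with the same rank and determinant and with bounded discriminant. By Fujita vanishing, $\mathcal V\otimes L^{-1}(-jA)$ has no higher cohomology for bounded $j$. A modification at a general point preserves $H^2$ and lowers a nonzero $h^0$ by one. Since $\chi(L(jA),x)>0$, we reach the class $x$ without creating $H^1$. Irreducibility proves (i).

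For (ii), take a general curve $D\in|H_i|$ and map it to $\mathbb P^1$ by a pencil in $|A|$. The direct image of $F\otimes L^{-1}|_D$ is $\bigoplus\O(b_l)$ with $0\leq b_l=O(t)$. Given $e$, choose monomials in each summand whose exponents are spaced at most $e$ apart. They span a space $W$ of dimension $O(1+t/e)$ such that
$$W\otimes H^0(\O_D(e))\to H^0(F\otimes L^{-1}|_D(e))$$
is onto. Lift these sections to $X$, for all $i$, and add boundedly many more to generate $F\otimes L^{-1}$. The kernel $K$ of the resulting surjection onto $F$ has $H^1(K\otimes L^{-1}|_D(e))=0$. Its quotients therefore have slope $\geq\mu(L)-O(e)$. Take for $e$ a small multiple of $t$.
\end{proof}

\subsection{Determinant bundles}
Write $\lambda(x,y)=\det\RH(x,y)$.

\begin{lemma}\label{det}
Let $F'$ be a family of torsion-free sheaves of rank $\rho$ and fixed determinant over a normal l.c.i.\ base $B_0$ of finite type. There is an open subset $B$ of a vector bundle over $B_0$, with complement of arbitrarily large codimension, over which we have
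$$0\to\O(-mA)^{\rho-1}\to F'\to I_{\mathcal Z}\otimes L'\to0,$$
with $\mathcal Z\to B$ finite and flat. If $Q$ is a family of perfect complexes with fixed determinant over any derived stack $\mathfrak Y$, then $\lambda(Q,F')$ splits as an external product on $\mathfrak Y\times B$. The splitting is compatible with base change and with additivity in $Q$.
\end{lemma}
\begin{proof}
Let $B$ parametrize $\rho-1$ sections of $F'(mA)$ that are independent outside a finite set. Sections dependent along a curve are dependent at some point of each of $j$ general ample curves. For $m\gg0$ this has codimension at least $j$.

The splitting comes from the additive isomorphism
$$\det\pi_*(Q^\vee\otimes L'|_{\mathcal Z})\cong\Nm_{\mathcal Z}(\det Q^\vee)\otimes(\det\pi_*L'|_{\mathcal Z})^{\rk Q}$$
of \cite[Section 7]{De}. It remains valid over derived bases, since the stacks of bundles and of short exact sequences on $\mathcal Z$ are smooth over $B$.
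\end{proof}

Pullback from $B_0$ to $B$ is an isomorphism on Picard groups and on units. It is injective on the cohomology of line bundles in any prescribed range of degrees.

\subsection{An auxiliary family}
Choose general curves $C_1,\dots,C_q\in|A|$ and put $T=\prod C_i$. The sum map $T\to\mathrm{Alb}(X)$ is generically finite and onto. Let $\omega\in H^0(K_T)$ be the pullback of a volume form.

\begin{lemma}\label{aux}
There are a bundle $\G$ on $X\times T$ and a bundle $V_0$ on $X$ of bounded rank with the following properties.
\begin{itemize}
\item[(i)] Each $\G_\tau$ has class $g$ and determinant $\det w\otimes\det v^{-1}$. In $K$-theory, $\G$ is a sum of external products minus one line bundle on each graph $\{x=\tau_i\}$.
\item[(ii)] Subsheaves of $\G_\tau$ of smaller rank have slope $<\gamma-|K_X\cdot h|$.
\item[(iii)] $V_0$ is polystable, with $m_*\leq\mu(V_0)\leq3\eta$. Its torsion-free quotients of rank $<R$ have slope $>\mu(V_0)+|K_X\cdot h|$.
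\item[(iv)] There is a surjection $V_0\to\G$ whose kernel has slopes $>-n_*$ on every fiber. Moreover $H^{\geq2}(X\times T,V_0^\vee\otimes\G)=0$.
\item[(v)] A general $F\in\M_w^\circ$ has $\Ext^{>0}(V_0,F)=0$, and is a quotient of $V_0$ with kernel of slopes $>-n_*$.
\end{itemize}
\end{lemma}
\begin{proof}
On $C_i\times C_i$, embed $N_i=\O(-\text{diagonal})\otimes(A^{-m}\boxtimes A^{-m})$ as a subbundle of $\O_X(C_i)^{\oplus n}|_{C_i\times C_i}$. Its preimage $\mathcal U_i$ on $X\times C_i$ is a bundle containing $\O^{\oplus n}$ with quotient $N_i$. These data do not depend on $t$. Take a general curve $C_0\in|\lceil t^{2/3}\rceil A|$ and put
$$\mathcal U^-=\O(-C_0)\oplus\O^{\oplus nq}\ \subset\ \mathcal U^+=\O\oplus\bigoplus\mathcal U_i.$$
Choose $L$ with $c_1(L)=-\nu(v)+(m_-+2\eta)h+O(1)$. Let $\G_0$ be a general stable bundle whose class and determinant are those of $g-L\otimes(\mathcal U^+/\mathcal U^-)$. We have $\Delta(\G_0)\geq ct^2$ and $\chi(L,g)=-f(\mu(L))+O(t)=O(t)$. Hence $\chi(L,\G_0)\geq ct^{4/3}$. Also $\chi(L,w)\geq s\alpha-O(t)$. So Lemma \ref{glob} applies to $\G_0$ and to $w$.

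Define $\G$ as the pushout of $L\otimes\mathcal U^+$ along a general map $L\otimes\mathcal U^-\to\G_0$. The kernel of $\mathcal U^-\to\mathcal U^+$ at $(x,\tau)$ is a sum of lines, one for each curve through $x$. These kernels form families of lines or planes of dimension at most $2$. Failure of injectivity on one of them has codimension at least $R-1\geq3$. Thus $\G$ is locally free, and (i) holds. Since $\G_0\subset\G_\tau\subset\G_0(\sum_{i\geq0}C_i)$, Lemma \ref{gen} gives (ii).

By Lemma \ref{glob}, $L\otimes(\mathcal U^+\oplus\O^{\oplus n'})$ surjects onto $\G$ for a bounded $n'$, with kernel of slopes $\geq\mu(L)-\varepsilon t$. By Lemma \ref{gen} we can fix a bundle $V_1$ of rank $R$ whose proper torsion-free quotients have slope $>\mu(V_1)+|K_X\cdot h|$. Twist it so that it generates all fibers of $\mathcal U^+$. This choice can be made before that of $\eta$.

Take $V_0=L\otimes V_1^{\oplus n''}$ with $n''$ large but bounded, and twist $\G$ by a sufficiently ample line bundle from $T$. Such a line bundle is generated by $q+1$ sections, so $n''$ stays bounded. As $m_*+n_*\geq ct$, properties (iii)--(v) hold for $\varepsilon$ small.
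\end{proof}

\section{Unstable objects}

\subsection{Complexes of class $w$}
For $m_*\leq m\leq\gamma$, let $\Q_m$ be the stack of perfect complexes $Q$ of class $w$, fixed determinant and Tor-amplitude $[-1,0]$, such that
\begin{itemize}
\item $\mathcal H^0(Q)$ has $\mu$-slopes $\geq m$, and $\mathcal H^1(Q^\vee)$ has $\mu'$-slopes $>n_*$;
\item outside a finite set, $\mathcal H^0(Q)$ is locally generated by $\rk V_0$ elements.
\end{itemize}
These conditions are open. The sheaf $\mathcal H^{-1}(Q)$ has slopes $<-n_*$. Since $m_*+n_*\geq ct$, any two such complexes have $\Ext$ groups only in degrees $0,1,2$. Thus $\Q_m$ is quasi-smooth.

\begin{proposition}\label{pQ}
Let $\L$ be a line bundle with the same weights as $\Theta_v$. Then $H^i(\Q_m,\L)\to H^i(\M_w^\circ,\L)$ is an isomorphism for all $i\leq p_g+1$, including $i<0$.
\end{proposition}
\begin{proof}
\emph{The strata.} Each $Q$ has a canonical filtration. Its factors $x_1,x_2,\dots$ are, in order:
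\begin{itemize}
\item the slope Harder--Narasimhan factors of $\mathcal H^0(Q)/\text{torsion}$, of ranks $\rho_i$ and slopes $m_1<\dots<m_p$;
\item a pure one-dimensional sheaf $S$, possibly zero, with $c_1(S)=D$ and degree $d_S$;
\item the objects $E_l^\vee[1]$, where the $E_l$ are the Harder--Narasimhan factors of $\mathcal H^1(Q^\vee)/\text{torsion}$, of ranks $\kappa_l$ and decreasing $\mu'$-slopes $n_l$.
\end{itemize}
The middle factor is a pure sheaf because it has Tor-amplitude $[-1,0]$ and vanishes generically. With $\kappa=\sum\kappa_l$, we have
$$st=\sum\rho_im_i+d_S+\sum\kappa_ln_l\geq(s+\kappa)m_*+\kappa n_*.$$
It follows that all degrees are $O(t)$, and that $\kappa<k/2$ or $\kappa=k=0$.

Stratify by the Chern characters of the factors. The sheaves $\mathcal H^0(Q)$ and $\mathcal H^1(Q^\vee)$ commute with base change, so their flags of quotients specialize, by properness of Quot schemes. Under specialization, either one of the finitely many Harder--Narasimhan polygons becomes more unstable, or the Euler characteristics of the quotients drop, or the filtration extends. These Euler characteristics are bounded above. Hence the strata can be well ordered so that each is closed in the open union of itself and its predecessors.

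We have $\Ext^{\leq0}(x_j,x_i)=0$ for $j>i$. The graded object lies in $\Q_m$, since it is isomorphic to $Q$ at points of codimension $1$. So the strata are $\Theta$-strata. By Lemmas \ref{loc} and \ref{gen}, it suffices to prove that an unstable stratum with $\psi\geq0$ at every vertex has
$$\mathrm{cod}:=\operatorname{vdim}\Q_m-\dim\mathfrak S\geq ct.$$

\emph{The torsion factor.} Refine the filtration by grouping the Harder--Narasimhan factors of $S$, for the slope $\chi/(c_1\cdot A)$, into sheaves $S_l$ with slopes in $[l,l+1)$. Fix $e$ with $eA-K_X$ base point free. For $l\geq l'$, the space $\Hom(S_l,S_{l'}\otimes K_X)$ lies in $\Hom(S_l,S_{l'}(eA))$, which vanishes if $l>l'+e$. It injects under restriction to a general curve in $|(e+1)A|$. By the bound on generators, its dimension is $O(\deg S_l)$. The other $\hom$ terms in \eqref{dim} are bounded. Since $\sum c_1(S_l)^2\leq d_S^2$, we obtain for the original filtration
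\begin{equation}\label{cod}\mathrm{cod}\geq-\sum_{i<j}\chi(x_j,x_i)-\tfrac12(d_S^2-D^2)-O(1+d_S).\end{equation}

\emph{The slopes.} Put $m_0=\sqrt{2\alpha}$. Treating $m_0\leq t/2$ and $m_0\geq t/2$ separately, we get from \eqref{orth}
\begin{equation}\label{m0}f(m_0)/s=m_0(t-m_0)\geq Ct/3.\end{equation}
On $[m_*,m_+-\eta]$ we have $f\geq\eta st/2$. So $\psi(x_1)\geq0$ and \eqref{f} force
$$m_1>m_+-\eta>m_0.$$

Suppose $S\neq0$, $\kappa=0$, and write $\chi(a,S)=re'$. Exactly,
$$\chi(S,w-S)=se'-b,\qquad\psi(w-S)=-ke'-b,\qquad b=st\,d_S-D^2-sK_X\cdot D.$$
As $st-d_S\geq sm_1\geq ct$, we have $b\geq ct\,d_S+(d_S^2-D^2)$. Thus $\psi(w-S)\geq0$ forces $k>0$ and $e'<0$. If $p=1$, then \eqref{cod} gives $\mathrm{cod}\geq ct$.

There remain the cases $\kappa>0$ and $p\geq2$. By what precedes, every vertex has rank $\rho<R/2$ and degree $0\leq d\leq st$. If $\rho<s$, its slope lies in $(m_0,t]$. In all cases $d(st-d)\geq2\alpha\rho(s-\rho)$, so \eqref{psi} gives
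\begin{equation}\label{eps}\epsilon(y_j)\geq-O(t)\quad\text{for every vertex}.\end{equation}

\emph{The estimate.} Let $\rho_i,d_i,\epsilon_i$ now refer to all the factors. We have $\sum\epsilon_i=O(t)$ and $\sum \mathbf c_i^\perp=0$. The perpendicular components contribute $-\frac12\sum(\mathbf c_i^\perp)^2$ to \eqref{cod}. This absorbs both the errors in \eqref{rr} and the term $\frac12(d_S^2-D^2)$. Hence
$$\mathrm{cod}\geq\sum_{i<j}(d_id_j-m_0^2\rho_i\rho_j)+\sum_j\rho_j\epsilon_j-O(t).$$
By \eqref{eps} and the Bogomolov inequality, up to $O(t)$,
\begin{align*}
\rho_j\epsilon_j&\geq-\rho_j\sum_{i<j}\epsilon_i\geq-\tfrac12\sum_{i<j}\rho_i\rho_j(m_i^2-m_0^2)&&(\rho_j>0),\\
\rho_j\epsilon_j&\geq\kappa_j\sum_{l>j}\epsilon_l\geq-\tfrac12\sum_{l>j}\kappa_j\kappa_l(n_l^2-m_0^2)&&(\rho_j=-\kappa_j<0).
\end{align*}
We collect the terms by pairs of factors.
\begin{itemize}
\item Two factors of positive rank, $i<j$, contribute at least $\rho_i\rho_j\big(m_im_j-\frac12(m_i^2+m_0^2)\big)\geq m_0(m_j-m_0)$.
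\item A factor of positive rank and $S$ contribute at least $\rho_im_0d_S$.
\item Two factors with ranks of opposite signs contribute at least $\rho_i\kappa_lm_0^2$.
\item Two factors of negative rank contribute at least $-\kappa_j\kappa_lm_0^2/2$.
\item A factor of negative rank and $S$ contribute at least $0$.
\end{itemize}
If $\kappa>0$, the total is at least $m_0^2(\kappa(s+\kappa)-\kappa^2/4)\geq2\alpha$. If $\kappa=0$ and $p\geq2$, then $m_p\geq t-d_S/s$, and the total is at least $m_0(t-m_0)$. By \eqref{m0}, $\mathrm{cod}\geq Ct/3-O(t)$ in both cases.
\end{proof}

\subsection{Sheaves and pairs of class $v$}

\begin{lemma}\label{ineq}
Let $k>0$ and $v=E_1+E_2$, with $E_1,E_2$ nonzero and torsion-free. Suppose $E_2$ is semistable of $\mu'$-slope $n\in[0,n_*]$, and $E_1$ has $\mu'$-slopes in $[-\gamma,n]$. Then $\psi(w+E_2^\vee)<0$.
\end{lemma}
\begin{proof}
Let $i,j$ be the ranks of $E_1,E_2$. Let $e_1,e_2$ be the top components of $\mathrm{ch}\cdot e^{-\nu(v)}$, so that $e_1+e_2=-r\alpha$. By \eqref{psi},
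$$\psi\leq(k-2j)e_2-jR\alpha-jn(st-jn)+O(t).$$
If $j\leq k/2$, then $e_2\leq jn^2/2$ gives $\psi\leq j(kn^2/2-stn-R\alpha)+O(t)$. This is negative on $[0,n_*]$ by the choice of $\eta$.

Let $j>k/2$. A slope $u\in[-\gamma,n]$ satisfies $u^2\leq(n-\gamma)u+n\gamma$. Applying the Bogomolov inequality to the factors of $E_1$, we get $e_1\leq n(r\gamma-jn)/2$. Since $jn\leq i\gamma$,
$$\psi\leq(2j-k)e_1-ik\alpha-jn(st-jn)+O(t)\leq-\tfrac12jnst-ik\alpha+O(t)<0.\qedhere$$
\end{proof}

Let $\E$ be the stack of torsion-free sheaves of class $v$ and fixed determinant, with $\mu'$-slopes in $[-\gamma,n_*]$.

\begin{proposition}\label{pE}
The map $H^i(\E,\Theta_w)\to H^i(\M_v^\circ,\Theta_w)$ is an isomorphism for $i\leq p_g+1$.
\end{proposition}
\begin{proof}
If $k>0$, stratify by the maximal destabilizing subsheaf $E_2$. The weight in Lemma \ref{loc}(ii) is $-\psi(w+E_2^\vee)>0$. We may therefore pass to the slope semistable stack, and then use Lemma \ref{gen}. If $k=0$, exchange $v$ and $w$. Then $\E$ is an open union of strata of $\Q_{t/2}$, and the proof of Proposition \ref{pQ} applies.
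\end{proof}

For $0\leq n\leq n_*$, let $\PP_n$ be the stack over $T\times\Lambda$ of nonzero maps
$$\G_\tau^\vee\otimes\xi^r\to E\otimes\xi^R.$$
Here $E$ is torsion-free of class $v$ and fixed determinant, with $\mu'$-slopes $\leq n$, and the cokernel has $\mu'$-slopes $\geq n$. For $n=0$ we also require that the torsion-free quotients of the cokernel have larger reduced Hilbert polynomial than $v$, with respect to $h$.

The dual of the cocone of such a map is a complex $Q$ of class $w$ and fixed determinant. This defines $\Theta_v$ on $\PP_n$, and a morphism $\PP_{n_*}\to\Q_\gamma$. The stack $\PP_n$ changes at only finitely many values of $n$. We write $\PP_{n\pm}\subset\PP_n$ for the adjacent ones.

\begin{proposition}\label{pP}
If $k>0$, then $\RG(\PP_n,\Theta_v)\to\RG(\PP_{n+},\Theta_v)$ is an isomorphism.
\end{proposition}
\begin{proof}
By Lemma \ref{aux}(ii), $E$ has $\mu'$-slopes $>-\gamma+|K_X\cdot h|$. Hence $\Ext^2(\G_\tau^\vee,E)=0$ and $\PP_n$ is quasi-smooth. Stratify the complement of $\PP_{n+}$ by the largest torsion-free quotient $E_2$ of the cokernel with slope $n$. Put $E_1=\ker(E\to E_2)$. The graded pair is $(\G_\tau^\vee\to E_1)\oplus(0\to E_2)$, and the normal complex is $\RH(\mathrm{Cone}(\G_\tau^\vee\to E_1),E_2)[1]$. The weight is again $-\psi(w+E_2^\vee)$, which is positive by Lemma \ref{ineq}.
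\end{proof}

\section{An interpolation formula}

\subsection{A residue identity}
Fix $\delta\geq2$. Let $\mathfrak B$ be the stack of perfect complexes $W$ of amplitude $[0,2]$ and rank $1-\delta$, with $h^0\leq1$. It is smooth where $h^0=0$. At a point with cohomology of dimensions $(1,\delta+j,j)$, a smooth chart is
$$\{(x,b)\in\mathbb C^{\delta+j}\times\mathrm{Mat}_{j\times(\delta+j)}:\ bx=0\}.$$
This is a classical complete intersection.

The stack $\mathfrak Z$ of complexes together with a fiberwise nonzero map $\ell\to W$ from a line bundle is the substack $x=0$. It is smooth, of codimension $\delta$. Where $j=0$, the Koszul complex gives a map
$$\cl:i_*\ell^{1-\delta}\to\det W[\delta]$$
which generates the corresponding invertible $\mathcal Ext^\delta$ sheaf. The locus $j>0$ has codimension $\delta+1$ in $\mathfrak Z$, so $\cl$ extends as a generator. For a family $W$ over any derived base, we denote the pullbacks by $Z_W$ and $\cl$.

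Let $U,W$ be two such families. Let $Y$ be perfect of amplitude $[0,1]$ and rank $1-\delta$. Suppose given a pairing $U\otimes W\to Y$ which is fiberwise injective on $H^0\otimes H^0$. On $Z_W$ the cone of $U\otimes\ell\to Y$ has amplitude $[0,1]$ and rank $0$. Let $\theta_W$ be its determinant section, and define $\theta_U$ on $Z_U$ likewise.

\begin{proposition}\label{res}
We have $\cl(\theta_U)=\pm\cl(\theta_W)$ in the $\delta$-th cohomology of
$$\mathcal N=\det U\otimes\det W\otimes\det Y^{-1}.$$
\end{proposition}
\begin{proof}
It suffices to treat the universal stack of such data. Its tangent complex over $\mathfrak B\times\mathfrak B$ is $\RH(\mathrm{Cone}(U\otimes W\to Y),Y)[1]$. By the injectivity assumption this lies in degrees $\leq0$. So the stack is smooth over $\mathfrak B\times\mathfrak B$, hence classical and Cohen--Macaulay.

Put $n=\delta-1$, $U'=U[1]$, $W'=W[1]$, $Y'=Y[1]$. These complexes have rank $n$. Maximal minors define $\wedge^nY'\to\det Y'$. Outside $Z_U\cup Z_W$, the complexes $U',W'$ have amplitude $[0,1]$, and we have the dual maps $\det U'\to\wedge^nU'$ and $\det W'\to\wedge^nW'$. The $n$-th symmetric power of $U'\otimes W'\to Y'[1]$ gives
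$$\det U'\otimes\det W'\to\wedge^nU'\otimes\wedge^nW'\to\wedge^nY'[n]\to\det Y'[n].$$
This is a class in $H^{\delta-1}(\mathcal N)$ on the complement of $Z_U\cup Z_W$. We claim that its boundary in $H^\delta_{Z_U\cup Z_W}(\mathcal N)$ is $n!\,(\pm\cl(\theta_U)\pm\cl(\theta_W))$. The proposition then follows from the long exact sequence.

By the Cohen--Macaulay property we may check the claim at generic points, say of $Z_W$. There $U'$ is a bundle and $W=[\O\xrightarrow{x}\O^\delta]$. Locally the pairing factors through $U\otimes W\to U$ and is given by a map $\phi:U'\to Y'$. Off $Z_W$ it is the product of $\phi$ with the Euler class $e\in\Ext^1(\O^\delta/x,\O)$. Our class is therefore $\det\phi\cdot e^n$. Now $\det\phi$ restricts to $\theta_W$, and $e^n$ is the \v Cech class $\pm n!/(x_1\cdots x_\delta)$.
\end{proof}

\subsection{Moduli of pairs}\label{pairs}
Let $(x,G)$ be $(v,\G^\vee)$ or $(w,\G)$, where $G$ may be twisted by a line bundle from $T$. In both cases $\chi(G-x,x)=0$. Suppose given a bundle $V$ on $X$ and a sequence
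$$0\to V'\to V\to G\to0,\qquad H^{\geq2}(X\times T,V^\vee\otimes G)=0.$$
The vanishing allows us to extend the surjection to $V\to G\otimes\xi^r$ over $T\times\Lambda$.

Let $N$ be open in the derived stack of pairs $V\to F$, where $F$ is a complex of class $x$ with arbitrary determinant. Let $K$ denote the cocone. We assume:
\begin{itemize}
\item[(a)] $N$ is a projective derived scheme, and every morphism $F_1\to F_2$ under $V$ between two of its points is an isomorphism;
\item[(b)] all the complexes $\RH(K_1,F_2)$ and $\RH(V',F)$ have amplitude $[0,1]$.
\end{itemize}
Then $N$ is quasi-smooth of virtual dimension $\delta=\chi(K,F)$. Its dualizing complex is $K_N[\delta]$, where $K_N=\lambda(K,F)^{-1}$; see \cite[Chapter 9]{GR}.

Define $(p,\xi):N\to P\times\Lambda$ by
$$\det F=\det x\otimes p\otimes\xi^{R\rk x}.$$
Let $N^0$ be the fiber $p=0$, and let $N^+\subset N^0$ be the fiber over the origin of $\Lambda$. Let $Z\subset N^0\times T$ be the derived locus where $V\to F$ factors through $G\otimes\xi^r$.

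Consider a normal l.c.i.\ variety $B$ with a map $B\to N^+$ sending smooth points to smooth points. Denote its family by $F'$, and assume $\Ext^1(V',F')=0$ on all fibers. Suppose that on $N^0\times T\times B$ we are given a splitting
$$\lambda(G\otimes\xi^r-F,F')^{-1}\cong\mathcal M\boxtimes\Theta_B.$$
On $Z\times B$, the determinant of $\RH(\mathrm{Cocone}(G\otimes\xi^r\to F),F')$ is a section $\theta$ of this bundle. Put $\L=\lambda(G\otimes\xi^r-F,F)^{-1}\otimes\mathcal M^{-1}$.

\begin{proposition}\label{int}
The bundle $\L$ is pulled back from $N^0$, and $\L|_B\cong\Theta_B$. There is a unit $c_B$ on $B$ such that, for all $u\in H^i(N^0,\L)$,
$$c_B\cdot u|_B=\tr_{N^0\times T}\big(\omega\cdot u\cdot\cl(\theta)\big)\quad\text{in }H^i(B,\Theta_B).$$
Here $\cl$ is attached to $Z\subset N^0\times T$ and does not depend on $B$.
\end{proposition}
\begin{proof}
On $N\times T\times B$, consider the complexes of morphisms of pairs
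\begin{gather*}U=[\O\to\RH(K,F')],\qquad W=[\O\to\RH(V',F)],\\ Y=[\O\to\RH(V',F')].\end{gather*}
The term $\O$ records the scalar by which a morphism acts on $V$. Composition $U\otimes W\to Y$ satisfies the hypotheses of Proposition \ref{res}, and
$$\mathcal N=K_N\otimes\lambda(G\otimes\xi^r-F,\,F-F').$$
Over $N^0$ we have $Z_W=Z\times B$ and $\theta_W=\theta$. By (a), $Z_U$ is the graph $T\times B$, and $\theta_U$ is a unit.

By Lemma \ref{aux}(i), $\mathcal N$ depends on $\tau$ only through the fibers of $\det F\otimes\det F'^{-1}$ at the points $\tau_i$. Since $\xi$ is trivial on curves, $\mathcal N$ is a bundle from $N\times B$ tensored with the pullback of the Poincar\'e bundle $\mathcal P^{\pm1}$ on $P\times\mathrm{Alb}(X)$. This proves that $\L$ comes from $N^0$. Setting $F=F'$ gives $\L|_B\cong\Theta_B$.

Restrict the identity of Proposition \ref{res} to $N^0$, multiply by $\omega$, and integrate over $T$. It remains to show that the left side becomes a unit times the class $[\Gamma]$ of the graph $\Gamma\subset N^0\times B$. Both classes lie in $H^{\delta-q}_\Gamma$. By Lemma \ref{loc}(i) and normality, we may check this over the smooth locus of $B$.

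There $N\to P\times\Lambda$ is smooth, so that \'etale locally $N=N^0\times P$. The map to $\mathfrak B$ classifying $U$ is quasi-smooth along the graph, because its restriction $T\times B\to\mathfrak Z$ is. It thus has finite Tor-dimension, and $\cl$ pulls back to a generator of $\mathcal Ext^\delta(\O_{Z_U},\mathcal N)$. Consequently $\cl(\theta_U)$ is, up to a unit, the product of $[\Gamma]$ with the pullback of
$$[0\times\mathrm{Alb}(X)]\in H^q(P\times\mathrm{Alb}(X),\mathcal P^{\pm1}).$$
The last class is nonzero, since it restricts to the class of a point on $P\times0$. The direct image of $\mathcal P^{\pm1}$ on $P$ is $\mathbb C_0[-q]$, by \cite[Section 13]{Mu}. By base change, the class restricts on $0\times\mathrm{Alb}(X)$ to a generator of $H^q(\O)$. Its pullback to $T$ pairs nontrivially with $\omega$.
\end{proof}

\section{The strange duality isomorphism}

We prove that the rank of $\mathsf D^+$ is at least $h^0(\M_v^\circ,\Theta_w)$ when $k>0$, and at least $h^0(\M_w^\circ,\Theta_v)$ for all $k\geq0$. When $k=0$, the second statement applies to both sides. Together these show that $\mathsf D^+$ is an isomorphism.

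\subsection{The larger rank and the proof of Theorem \ref{t2}}\label{large}
Assume $k>0$, and use the polarization $h$. Take $(x,G)=(v,\G^\vee)$, and let $V$ be a sum of copies of a very negative line bundle. Let $N$ parametrize pairs $V\to E$, with $E$ Gieseker semistable, such that the map is nonzero and its image lies in no proper subsheaf with the same reduced Hilbert polynomial.

These are the stable pairs for a small parameter. They form a projective fine moduli space \cite[Theorem 1]{L}, polarized by a determinant bundle. The cokernel of a pair has no maps to a semistable sheaf of class $v$. Assumptions (a) and (b) follow. Moreover $\Ext^1(V',E)=\Ext^2(\G_\tau^\vee,E)=0$.

The scheme $N^+$ is open in the vector bundle $\Hom(V,E)$ over $\M_v^+$, so it is normal and l.c.i. Stratify its complement by the largest quotient $E_2$ of the cokernel with the reduced Hilbert polynomial of $v$. The weight in Lemma \ref{loc}(ii) is $\chi(V,E_2)$ plus a term bounded independently of $V$, so it is positive. Taking weights for the scalars, we obtain
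$$\RG(N^+,\Theta_w)=\RG(\M_v^+,\Theta_w).$$

Let $B\to N^+$ be as in Lemma \ref{det}, chosen so that pullback is injective in all degrees. Denote its family by $E'$. The class $\G^\vee\otimes\xi^r-E$ has fixed determinant over $N^0\times T$. Lemma \ref{det} therefore provides the splitting required in Section \ref{pairs}, with $\Theta_B=\Theta_w$ and $\L|_{N^+}=\Theta_w$. The unit $c_B$ is constant.

Let $\varphi$ be a linear functional on $H^i(B,\Theta_w)$. If $i=0$, assume that $\varphi$ kills $\theta(\cdot,F)$ for all $F\in\M_w^\circ$. Consider any stack of complexes $Q$ of class $w$ and fixed determinant for which $\RG(E'\otimes Q)$ always has amplitude $[0,1]$. Applying $\varphi$ to the determinant section gives a class
$$\theta_\varphi\in H^{-i}(\Theta_v),$$
compatible with pullback by Lemma \ref{det}. The amplitude condition holds on $\Q_\gamma$ and on all $\PP_n$. Indeed, $\Hom(\mathcal H^1(Q^\vee),E')=0$, and $\mathcal H^0(Q)$ has slopes $\geq\gamma$.

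By Proposition \ref{pQ}, $\theta_\varphi$ vanishes on $\Q_\gamma$, hence on $\PP_{n_*}$. If it vanishes on $\PP_{n+}$, it vanishes on $\PP_n$ by Proposition \ref{pP}, and so on $\PP_{n-}$. Thus it vanishes on $\PP_0$. Since $Z$ maps to $\PP_0$, it vanishes on $Z$. Proposition \ref{int} now gives
\begin{equation}\label{kill}\varphi(u|_B)=0\qquad\text{for all }u\in H^i(N^0,\L).\end{equation}

Let $i$ be the largest degree with $H^i(N^+,\Theta_w)\neq0$, if there is one. Every class of this degree lifts to $N^0$, because the filtration of $\O_\Lambda$ puts the obstructions in degrees $\geq i+2$. By \eqref{kill} we must have $i=0$, which proves the vanishing in Theorem \ref{t2}. For $i=0$, \eqref{kill} says that the sections $\theta(\cdot,F)$ span $H^0(\M_v^+,\Theta_w)$.

\subsection{The smaller rank}
Now let $k\geq0$, $(x,G)=(w,\G)$ and $V=V_0$. Let $N$ parametrize the pairs $V_0\to F$ such that $K^\vee$ is a torsion-free sheaf with $\mu'$-slopes $<n_*$, and the cokernel of $V_0^\vee\to K^\vee$ has $\mu'$-slopes $>n_*$. The dual pairs $V_0^\vee\to K^\vee$ are the stable pairs for a generic parameter, so (a) holds by \cite{L}. By Lemma \ref{aux}(iii), removing the twist $\xi^R$ defines a morphism
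$$N^0\to\Q_{m_*}\times\Lambda.$$

We check (b). In degree $-1$, the groups $\Hom(\mathcal H^1(F_2^\vee),K_1^\vee)$ and $\Hom(V',\mathcal H^{-1}(F))$ vanish by slopes. We saw that $\mathcal H^0(F)$ has rank $\leq R/2$. Hence $\Ext^2(V_0,F)=0$ by Lemma \ref{aux}(iii), which gives the vanishing in degree $2$.

By Lemma \ref{aux}(v), a general $F'\in\M_w^\circ$ underlies a smooth point of $N^+$, with $\Ext^1(V',F')=0$. We take this point as $B$. Fix one such sheaf $F_0$. Line bundles on $\Lambda$ are trivial, so the proof of Lemma \ref{det} identifies $\lambda(\cdot,F')$ with $\lambda(\cdot,F_0)$ on complexes whose determinant varies only along $\Lambda$. Thus $\mathcal M$ and
$$\L=\lambda(\G\otimes\xi^r-F,\,F-F_0)^{-1}$$
do not depend on $F'$. The bundle $\L$ comes from $\Q_{m_*}\times\Lambda$ and has the weights of $\Theta_v$.

Over $\M_w^\circ\times\Lambda$, the bundle $\L$ is the pullback of $\Theta_v$. To see this, write $F=F^+\otimes\xi^R$ and present $F^+$ as in Lemma \ref{det}. The factor $\lambda(F,F)$ does not depend on $\xi$. The factors $\lambda(\G\otimes\xi^r,F)$ and $\lambda(F,F_0)$ depend on $\xi$ through $\Nm_{\mathcal Z}(\xi)^{-Rs}$ and $\Nm_{\mathcal Z}(\xi)^{Rs}$, which cancel. This triviality descends to $\M_w^\circ$, because pullback is injective on $H^j(\O)$ for $j\leq p_g+1$.

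By Proposition \ref{pQ} and the filtration of $\O_\Lambda$, each $u\in H^0(\M_w^\circ,\Theta_v)$ now extends uniquely to a section $\tilde u$ of $\L$ on $\Q_{m_*}\times\Lambda$.

On $Z$, the dual of the cocone of $\G\otimes\xi^r\to F$ is the kernel of the surjection $K^\vee\to V'^\vee$. It is torsion-free, and its $\mu'$-slopes lie in $[-\gamma,n_*]$. Comparing determinants, it has the form $E\otimes\xi^{-kR/r}$ with $E\in\E$. The section in Proposition \ref{int} is therefore pulled back from the determinant section
$$\theta_{F'}\in H^0(\E\times\Lambda,\mathcal M)$$
of $\RG(E\otimes\xi^{-kR/r}\otimes F')$. We obtain
$$\tr\big(\omega\cdot\tilde u\cdot\cl(\theta_{F'})\big)=c_{F'}\,u(F'),\qquad c_{F'}\neq0,$$
with $c_{F'}$ independent of $u$. Evaluations at general points span $H^0(\M_w^\circ,\Theta_v)^\vee$. Hence the $\theta_{F'}$ span a space of dimension at least $h^0(\M_w^\circ,\Theta_v)$.

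This space injects into $H^0(\E,\Theta_w)=H^0(\M_v^\circ,\Theta_w)$. If $k=0$, this is because the $\theta_{F'}$ are pulled back from $\E$. If $k>0$, the kernel of restriction from $\E\times\Lambda$ is built from the groups $H^j(\E,\Theta_w)$ with $1\leq j\leq p_g$. These vanish by Proposition \ref{pE} and Section \ref{large}. Therefore $\mathsf D^+$ has rank at least $h^0(\M_w^\circ,\Theta_v)$, and it is an isomorphism.

\subsection{The theta divisor}
It remains to show that $\Theta_w$ has a nonzero section. As in Lemma \ref{glob}, a general $E\in\M_v^\circ$ is a deformation of a modification, at general points, of a stable bundle $\mathcal V$ of bounded discriminant. So $E$ is stable on a general curve $D\in|mA|$ of genus $\geq3$, with $m$ bounded. Fix $o\in D$, and a class $w_0$ of rank $r$ on $D$ with $\chi(v\cdot w_0)=0$. For a bounded integer $l$ to be chosen, write, numerically and on determinants,
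$$w=\sum_{j=1}^sw_j+lw_0-e[\O_o],\qquad w_j=[L_j\otimes I_{Z_j}].$$
Here $c_1(L_j)=\nu(w)+O(1)$, and the $Z_j$ are general sets of points, of lengths chosen so that $0\leq n_j:=\chi(v\cdot w_j)<r$. Then $\sum n_j=re$.

Filter $\mathcal V$ by rank $1$ sheaves with $c_1=\nu(v)+O(1)$. After tensoring by $L_j$, each has no higher cohomology and has $|Z_j|+\alpha+O(t)$ sections. Hence $\mathcal V\otimes L_j\otimes I_{Z_j\cup o}$ has no higher cohomology. Modifying at general points, we find for general $E$ that
$$H^1(E\otimes L_j\otimes I_{Z_j})=0,\qquad H^0(E\otimes L_j\otimes I_{Z_j})\hookrightarrow E_o.$$
Minors of the evaluation at $o$ thus give generically nonzero maps $\wedge^{n_j}E_o^\vee\to\Theta_{w_j}$. They are defined wherever $E$ is locally free along $D$, that is, outside codimension $2$. Their product is a nonzero map
$$\mathcal W=(\det E_o)^e\otimes\bigotimes_j\wedge^{n_j}E_o^\vee\ \longrightarrow\ \Theta_w\otimes\Theta_{w_0}^{-l}.$$

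The bundle $\mathcal W$ descends to the moduli space of stable bundles on $D$ with fixed determinant, where $\Theta_{w_0}$ is ample. There are finitely many possibilities for $\mathcal W$. So $\mathcal W\otimes\Theta_{w_0}^l$ is globally generated there for a bounded $l$. Its sections extend to the stack of all bundles on $D$ with this determinant, since the nonstable locus has codimension at least $2$. Pulling them back gives a nonzero section of $\Theta_w$.

As $\mathsf D^+$ is an isomorphism, $\theta\neq0$. This completes the proofs of Theorems \ref{t1} and \ref{t2}.\qed

\end{document}
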